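\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\operatorname{H}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Surjectivity on rational points without geometric sections}
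\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth projective variety $X$ over $\Q$ and a morphism $X\to\P^{1}$, with generic fiber of general type, which is surjective on rational points and has no section, not even over $\CC$. More generally, every smooth projective variety over a number field is the image of another one under a morphism which is surjective on points of bounded degree and contracts all curves of bounded genus. As an application we find a polynomial $F$ which represents every rational number, although $F=t$ has no solution in $\CC(t)$. The results are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hilbert's irreducibility theorem gives a geometric reason for an arithmetic phenomenon: if a generically finite morphism to $\P^{1}$ hits every rational point, it does so because it has a generic section. G. Bresciani extended this to fibers of positive dimension. Following him, call a scheme of finite type \emph{geometrically mordellic}, or \emph{GeM}, if over an algebraic closure all of its subvarieties are of general type.

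\begin{theorem*}[{Bresciani \cite[Theorem A]{bre21}}]
Assume the weak Bombieri-Lang conjecture. Let $k$ be a number field and $X\to\P^{1}_{k}$ a morphism of finite type with GeM generic fiber. If $X(k)\to\P^{1}(k)$ is surjective, then there is a generic section.
\end{theorem*}

A proof of the conjecture has recently been announced \cite{oai26b}, and we are left with the problem of understanding what happens for arbitrary fibers.

A section over $k$ is too much to ask for. The equation $t^{2}=(x_{1}^{2}+x_{2}^{2}+x_{3}^{2}+x_{4}^{2})^{2}$ has a rational solution for every $t\in\Q$, and it has none in $\Q(t)$. Still, geometry accounts for this example: it has a \emph{pseudo-section}, namely a subvariety dominating the base with rationally connected general fiber. By the theorem of Graber, Harris and Starr \cite{ghs03}, a proper morphism to a curve with a pseudo-section has a section over $\CC$.

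Graber, Harris, Mazur and Starr proved that pseudo-sections are the whole story in complex geometry: a proper morphism which has a section over every curve in the base has a pseudo-section \cite{ghms05}. They asked whether an arithmetic analogue holds, with points over number fields in place of curves \cite{ghms04}. The statement which would extend the theorems of Hilbert and Bresciani to all fibers is that a morphism to $\P^{1}$ which is surjective on rational points has a pseudo-section.

We prove that this is false, already for projective families of varieties of general type.

\begin{TA}
There exist a smooth projective variety $X$ over $\Q$ and a morphism $f:X\to\P^{1}$, whose generic fiber is a variety with ample canonical bundle, such that
\begin{enumerate}[(i)]
\item $X(\Q)\to\P^{1}(\Q)$ is surjective,
\item every rational or elliptic curve in $X_{\CC}$ is contained in a fiber of $f$.
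\end{enumerate}
In particular, $f$ has neither a section nor a pseudo-section over $\CC$.
\end{TA}

The statement cannot be rescued by changing the base, by assuming surjectivity over all extensions up to some degree, or by asking only for a multisection of bounded genus.

\begin{TB}
Let $Y$ be a smooth projective variety over a number field $k$, and let $d\ge1$, $g\ge 0$ be integers. There exist a smooth projective variety $X$ over $k$ with ample canonical bundle and a morphism $f:X\to Y$ such that
\begin{enumerate}[(i)]
\item $X(h)\to Y(h)$ is surjective for every extension $h/k$ of degree at most $d$,
\item every curve in $X_{\CC}$ of geometric genus at most $g$ is contained in a fiber of $f$.
\end{enumerate}
\end{TB}

Bresciani applied his theorem to rule out polynomial bijections $\Q\times\Q\to\Q$. The idea, proposed by T. Tao \cite{tao19}, is that surjectivity should come from a solution in rational functions, which is incompatible with injectivity. In many variables, surjectivity does not need to come from such a solution, even allowing complex coefficients.

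\begin{TC}
For all integers $d,e\ge1$ there exists a polynomial $F\in\Z[x_{1},\dots,x_{n}]$, for some $n$, such that
\begin{enumerate}[(i)]
\item $F:h^{n}\to h$ is surjective for every number field $h$ of degree at most $d$,
\item if $x_{1},\dots,x_{n}\in\CC(t)$, then $F(x_{1},\dots,x_{n})$ is either constant or of degree greater than $e$.
\end{enumerate}
In particular $F(\Q^{n})=\Q$, and the equation $F=t$ has no solution in $\CC(t)$.
\end{TC}

We remark that root numbers have long predicted rational points which are not explained by sections. Cassels and Schinzel \cite{cs82} found an elliptic curve of rank $0$ over $\Q(t)$ all of whose rational specializations should have positive rank. Their example rests on the parity conjecture, and it is not proper once the torsion sections are removed.

Our source of rational points is the recent work on Hilbert's tenth problem over $\Q$. T. Pheidas \cite{phe00} proposed to attack that problem with a diophantine condition forcing the poles of a rational number to have even order. Following OpenAI \cite{oai26a}, and using the work of Tian, Yuan and Zhang on congruent numbers \cite{tyz17}, Bhargava and Burungale \cite{bb26} proved that, up to conditions at $2$ and $\infty$, the equation
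\begin{equation}\label{bbeq}
(1-c)(u_{1}^{4}-c^{2})(u_{2}^{4}-c^{2})=w^{2}
\end{equation}
has a rational solution exactly when $c$ has square denominator, see Proposition \ref{bb}. This is the only result of \cite{bb26} that we use.

Let us summarize the strategy. Take an elliptic curve $E$ of positive rank, and substitute $c=\mu t/x(Q)^{2}$ in \eqref{bbeq}, where $Q$ is a variable point of $E$ with $x(Q)\neq0,\infty$ and $\mu$ ranges over a suitable finite set. For $t\in\Q$ we can cancel the poles of odd order by choosing $Q$ close to the origin at finitely many places, as is done in \cite{bb26}. Over $\CC(t)$ the point $Q$ is constant, hence $c$ has a simple pole and there is no solution.

This gives a family without sections, but it is far from Theorem A. The obstruction disappears after the base change $t\mapsto t^{2}$. More seriously, the family is not proper, and the obstruction says nothing about the locus $Q=O$, which is exactly where the rational solutions accumulate. Poonen's device for replacing an open variety with a projective one \cite{poo09} does not help, since it uses rationally connected fibers. We solve both problems by requiring that $Q$ reduces to the origin at some primes and to a point of order two at others, so that \emph{every} constant point is obstructed. The rational points of $E$ can satisfy this when the parameter is given by a suitable configuration of primes. We then use the theorem of Green, Tao and Ziegler to reach all of $\P^{1}(\Q)$ from these special parameters through a finite correspondence. Prime values of linear forms are also used to control reductions of elliptic curves in \cite{oai26a, bb26, kpv26}, for a different purpose.

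Two problems are not settled here. The variety in Theorem B depends on $d$, so we do not answer the question of \cite{ghms04} in its original form, which assumes surjectivity over all finite extensions at once. Moreover, Theorem C does not decide whether there are polynomial bijections $\Q^{n}\to\Q$ for large $n$.

\subsection*{Conventions}

Number fields are subfields of $\bar{\Q}\subseteq\CC$. Varieties are geometrically integral, while projective schemes may be disconnected and singular. If $Y$ is a scheme over $\Q$ and $y\in Y(\bar{\Q})$, we write $\Q(y)$ for the field of definition of $y$. The degree of an element of $\CC(t)$ is its degree as a map $\P^{1}\to\P^{1}$, and all constants have degree $0$. An integer $g\ge0$ is fixed throughout Sections \ref{sec:double}, \ref{sec:prime} and \ref{sec:all}.

\section{Liftable sets and double fibers}\label{sec:double}

In this section we set up a language for moving our problem from one base to another, and we put the result of Bhargava and Burungale in a projective form.

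\subsection{Liftable sets}

\begin{definition}
A morphism $f:X\to Y$ of projective schemes over a number field is \emph{contracting} if $f\circ\phi$ is constant for every smooth, projective, connected complex curve $T$ of genus at most $g$ and every morphism $\phi:T\to X_{\CC}$.

If $Y$ is a projective scheme over $\Q$, a subset $\Sigma\subseteq Y(\bar{\Q})$ is \emph{liftable} if there exist a projective scheme $X$ over $\Q$ and a contracting morphism $X\to Y$ such that every $y\in\Sigma$ is the image of a point of $X(\Q(y))$.
\end{definition}

Clearly finite sets are liftable, and liftable sets are stable under subsets, finite unions and automorphisms of $Y$. Our main task is to show that $\P^{1}(\Q)$ is liftable.

\begin{lemma}\label{corr}
Let $Y,Y_{1},\dots,Y_{r}$ be projective schemes over $\Q$, and let $\Sigma_{i}\subseteq Y_{i}(\bar{\Q})$ be liftable. Let $I\subseteq Y\times\prod_{i}Y_{i}$ be a closed subscheme such that $I\to\prod_{i}Y_{i}$ has finite fibers. Then the set of $y\in Y(\bar{\Q})$ for which there exist $y_{i}\in\Sigma_{i}$ defined over $\Q(y)$ with $(y,y_{1},\dots,y_{r})\in I$ is liftable.
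\end{lemma}

\begin{proof}
Choose contracting morphisms $X_{i}\to Y_{i}$ lifting $\Sigma_{i}$, and let $X\subseteq Y\times\prod_{i}X_{i}$ be the inverse image of $I$. Every $y$ as in the statement lifts to $X(\Q(y))$. If $T\to X_{\CC}$ is a morphism from a curve of genus at most $g$, then $T\to Y_{i,\CC}$ is constant for every $i$. Thus $T$ maps to a single fiber of $I\to\prod_{i}Y_{i}$, and $T\to Y_{\CC}$ is constant.
\end{proof}

\subsection{A family with a double fiber}

\begin{proposition}[{Bhargava, Burungale \cite[Lemma 2.2]{bb26}}]\label{bb}
Let $c$ be a rational number such that $v_{p}(c)$ is either even or positive for every prime $p$. Assume that $0<c<1$, that $v_{2}(c)\ge3$ and that the squarefree integer in $c\Q^{\times2}$ is congruent to $7$ modulo $8$. Then \eqref{bbeq} has a solution $(u_{1},u_{2},w)\in\Q^{3}$.\qed
\end{proposition}

Let us say that $c$ is \emph{good} if it satisfies the hypotheses of Proposition \ref{bb}.

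\begin{corollary}\label{double}
There exist a projective scheme $S$ over $\Q$ and a morphism $c:S\to\P^{1}$ with the following properties.
\begin{enumerate}[(i)]
\item Every good rational number is in $c(S(\Q))$.
\item If $T$ is a smooth connected complex curve and $\phi:T\to S_{\CC}$ is a morphism with $c\circ\phi$ non-constant, then all the poles of $c\circ\phi$ have even order.
\end{enumerate}
\end{corollary}

\begin{proof}
Partition the subscheme of $\mathbb{G}_{m}\times\A^{3}$ defined by \eqref{bbeq} into finitely many smooth, connected, locally closed subschemes. By resolution of singularities, each of them has a smooth projective compactification on which the coordinate $c$ extends to a morphism to $\P^{1}$. Let $S$ be the disjoint union of these compactifications. Property (i) follows from Proposition \ref{bb}.

Let $v$ be the valuation associated with a prime divisor of $S$. We repeat the elementary half of \cite[Lemma 2.2]{bb26} for $v$. Suppose that $v(c)$ is negative and odd. Then $v(1-c)=v(c)$ is odd. Since $v(c^{2})\equiv2\pmod 4$, we have $v(u_{i}^{4})\neq v(c^{2})$, hence $v(u_{i}^{4}-c^{2})$ is finite and even. The left hand side of \eqref{bbeq} then has odd valuation, which is impossible.

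It follows that $c^{*}(\infty)=2D$ for some effective divisor $D$, which is Cartier because $S$ is smooth. The polar divisor of $c\circ\phi$ is $2\phi^{*}D$, and we get (ii).
\end{proof}

\section{Lifting configurations of primes}\label{sec:prime}

We now construct a first infinite liftable set, see Proposition \ref{prime}. The asymmetry between arithmetic and geometry that we exploit is simple: a rational point of an elliptic curve can reduce to two different torsion points at two different primes, while a constant map cannot take two different values.

\subsection{Prescribing reductions}

\begin{lemma}\label{ell}
There exist elliptic curves $E_{0},\dots,E_{g}$ over $\Q$ in Weierstrass form, a positive multiple $N$ of $(8g+23)!$ and distinct integers $0<r_{0},r_{1}<N$ prime to $N$ with the following properties.
\begin{enumerate}[(i)]
\item The curves $E_{j}$ are pairwise non-isogenous over $\CC$.
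\item Let $\Pi_{0},\Pi_{1}$ be non-empty finite sets of primes with $p\equiv r_{\epsilon}\pmod N$ for $p\in\Pi_{\epsilon}$. For every $j$ there exists a point $Q_{j}\in E_{j}(\Q)\setminus\{O\}$ such that $v_{p}(x(Q_{j}))<0$ for $p\in\Pi_{0}$ and $v_{p}(x(Q_{j}))>0$ for $p\in\Pi_{1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $\Delta(m)=(m^{2}+3)^{2}-8$ is separable modulo every odd prime, and $\Delta(0)=1$. Choose distinct odd primes $\ell_{0},\dots,\ell_{g}$ modulo which $\Delta$ has a root. By the Chinese remainder theorem, there are integers $m_{0},\dots,m_{g}$ such that $\Delta_{j}=\Delta(m_{j})$ has valuation $1$ at $\ell_{j}$ and valuation $0$ at $\ell_{i}$ for $i\neq j$. Define
\[E_{j}:\ y^{2}=x^{3}+(m_{j}^{2}+3)x^{2}+2x,\qquad P_{j}=(-1,m_{j})\in E_{j}(\Q).\]
The discriminant of $E_{j}$ is $64\Delta_{j}$ and its modular invariant is $64(\Delta_{j}+2)^{3}/\Delta_{j}$. Thus $E_{j}$ has potentially good reduction at $\ell_{i}$ if and only if $i\neq j$. This property is invariant under isogeny, and (i) follows.

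The numbers $-1,2,\Delta_{0},\dots,\Delta_{g}$ are independent in $\Q^{\times}/\Q^{\times2}$, and their square roots are in the cyclotomic field of level $N=(8g+23)!\prod_{j}\Delta_{j}$. We may therefore choose $r_{0},r_{1}$ so that, for every prime $p\equiv r_{\epsilon}\pmod N$ and every $j$,
\[\left(\frac{2}{p}\right)=\left(\frac{\Delta_{j}}{p}\right)=-1,\qquad\left(\frac{-1}{p}\right)=(-1)^{\epsilon}.\]

Let $p$ be such a prime, so that $E_{j}$ has good reduction at $p$. Since $\Delta_{j}$ is the discriminant of $x^{2}+(m_{j}^{2}+3)x+2$, the only point of order two in $E_{j}(\F_{p})$ is $\Theta=(0,0)$. Descent by $2$-isogeny gives a homomorphism
\[\alpha:E_{j}(\F_{p})\to\F_{p}^{\times}/\F_{p}^{\times2}\]
with $\alpha(x,y)=x$ for $x\neq0$ and $\alpha(\Theta)=2$, see \cite[X.4.9]{sil09}. As $\alpha(\Theta)$ is non-trivial, $\Theta$ is not divisible by $2$, hence the $2$-Sylow subgroup of $E_{j}(\F_{p})$ is $\{O,\Theta\}$.

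Let $\nu$ be the product of the odd numbers $|E_{j}(\F_{p})|/2$ for $p\in\Pi_{0}\cup\Pi_{1}$, and let $Q_{j}=\nu P_{j}$. At each of these primes $Q_{j}$ reduces to $O$ or to $\Theta$, and $\alpha(Q_{j})=\alpha(P_{j})$ is the class of $-1$. It follows that $Q_{j}$ reduces to $O$ for $p\in\Pi_{0}$ and to $\Theta$ for $p\in\Pi_{1}$, which is (ii).
\end{proof}

\subsection{Prime points}

Fix $E_{j},N,r_{0},r_{1}$ as in Lemma \ref{ell}. Write
\[\rho_{\epsilon,i}=r_{\epsilon}+iN,\qquad \epsilon\in\{0,1\},\quad 0\le i\le 2g+4,\]
and let $R$ be the set of these $4g+10$ distinct positive integers.

\begin{definition}
A point of $\P^{1}(\Q)$ is \emph{prime} if it can be written as $(a:b)$ with $a,b$ positive integers such that, for every $\rho\in R$, the number $\rho a+b$ is a prime congruent to $\rho$ modulo $N$.
\end{definition}

\begin{proposition}\label{prime}
The set of prime points of $\P^{1}(\Q)$ is liftable.
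\end{proposition}

\begin{proof}
On each curve $E_{j}$, consider the two morphisms to $\P^{1}$ given by
\[\xi_{0}=\frac{1}{x^{2}+x+1},\qquad\xi_{1}=\frac{x^{2}}{x^{2}-x+1}.\]
Their divisors have disjoint supports. Hence, for every $Q\in E_{j}(\CC)$, at least one of $\xi_{0}(Q),\xi_{1}(Q)$ is in $\CC^{\times}$. Set $\lambda=23\cdot(4/27)^{2}$.

Let $c:S\to\P^{1}$ be as in Corollary \ref{double}. Take the product of $\P^{1}$, of the curves $E_{0},\dots,E_{g}$ and of one copy of $S$ for each triple $(j,\epsilon,i)$ with $0\le j\le g$, $\epsilon\in\{0,1\}$ and $1\le i\le 2g+4$. Denote the components of a point by $z=(a:b)$, $Q_{j}$ and $s_{j,\epsilon,i}$. Let $V$ be the closed subscheme defined by the equations
\begin{equation}\label{veq}
c(s_{j,\epsilon,i})=\lambda\,\xi_{\epsilon}(Q_{j})^{2}\,\frac{\rho_{\epsilon,0}\,a+b}{\rho_{\epsilon,i}\,a+b}
\end{equation}
with denominators cleared. Explicitly, if $c(s_{j,\epsilon,i})=(c':c'')$ and $\xi_{\epsilon}(Q_{j})=(\xi':\xi'')$, the equation is $c'\xi''^{2}(\rho_{\epsilon,i}a+b)=\lambda c''\xi'^{2}(\rho_{\epsilon,0}a+b)$. The scheme $V$ is projective.

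Let us first show that $z:V\to\P^{1}$ is contracting. Suppose that $T\to V_{\CC}$ is a morphism from a curve of genus at most $g$, and that $z:T\to\P^{1}$ has degree $\delta>0$. The Jacobian of $T$ cannot have $g+1$ pairwise non-isogenous elliptic quotients, hence $Q_{j}:T\to E_{j,\CC}$ is constant for some $j$. Choose $\epsilon$ with $\xi_{\epsilon}(Q_{j})\in\CC^{\times}$. For this choice of $j$ and $\epsilon$, \eqref{veq} is an equality of non-constant rational functions on $T$, and the polar divisor of the right hand side is the pullback along $z$ of the point $(1:-\rho_{\epsilon,i})$. By Corollary \ref{double}, all the ramification indexes of $z$ over these $2g+4$ points are even. The Riemann-Hurwitz formula gives
\[2g-2\ge-2\delta+(2g+4)\frac{\delta}{2}=g\delta,\]
which is absurd since $\delta\ge2$.

Let us now show that a prime point $(a:b)$ lifts to $V(\Q)$. Write $p_{\epsilon,i}=\rho_{\epsilon,i}a+b$, and let $Q_{0},\dots,Q_{g}$ be the points given by Lemma \ref{ell} for the sets $\Pi_{\epsilon}=\{p_{\epsilon,0},\dots,p_{\epsilon,2g+4}\}$. Observe that $x(Q_{j})\in\Q^{\times}$. By Corollary \ref{double}, it is enough to check that
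\[c=\lambda\,\xi^{2}\,\frac{p_{\epsilon,0}}{p_{\epsilon,i}},\qquad\text{where }\xi=\xi_{\epsilon}(Q_{j}),\]
is good for every $j$, every $\epsilon$ and every $i\ge1$.

We have $\xi=1/(u^{2}+u+1)$, with $u=x(Q_{j})$ if $\epsilon=0$ and $u=-1/x(Q_{j})$ if $\epsilon=1$. In both cases $v_{p}(u)<0$ for $p\in\Pi_{\epsilon}$, and thus $v_{p}(\xi)>0$ for these primes. Moreover $0<\xi\le4/3$, and $v_{2}(\xi),v_{23}(\xi)\ge0$ because $u^{2}+u+1$ has no roots modulo $2$ or $23$. Since $p_{\epsilon,0}<p_{\epsilon,i}$, and neither of them divides $N$, we get
\[0<c<\frac{16}{9}\lambda=\frac{5888}{6561}<1,\qquad v_{2}(c)\ge4.\]
The primes at which $c$ has odd valuation are exactly $23$, $p_{\epsilon,0}$ and $p_{\epsilon,i}$, and by the above the valuation is positive at each of them. Finally $p_{\epsilon,0}\equiv p_{\epsilon,i}\pmod 8$, hence $23\,p_{\epsilon,0}\,p_{\epsilon,i}\equiv7\pmod8$. Thus $c$ is good.
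\end{proof}

\begin{remark}
The Riemann-Hurwitz argument is the usual one for fibrations with many double fibers, and such fibrations have rational points in only finitely many fibers \cite{css97}. There is no contradiction, because the double fibers of $V\to\P^{1}$ appear only after fixing $Q_{j}$, and the points $Q_{j}$ that we use vary with $(a:b)$.
\end{remark}

\section{Lifting all points}\label{sec:all}

\subsection{From prime points to rational points}

The following is a special case of \cite[Corollary 1.9]{gt10}. The conjectures assumed there were proved in \cite{gt12} and \cite{gtz12}.

\begin{proposition}[Green, Tao, Ziegler]\label{gtz}
Let $\psi_{1},\dots,\psi_{s}\in\Z[A,B]$ be polynomials of degree one whose linear parts have positive coefficients and are pairwise non-proportional. Assume that no prime divides all the values of $\prod_{i}\psi_{i}$ on $\Z^{2}$. Then there are positive integers $A,B$ such that $\psi_{i}(A,B)$ is prime for every $i$.\qed
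\end{proposition}

It would not be enough to write every $t\in\Q$ as a rational function of a few prime points: resolving the indeterminacy of that function would create rational curves on which $t$ varies. This is why we use a finite correspondence.

\begin{proposition}\label{line}
The set $\P^{1}(\Q)$ is liftable.
\end{proposition}

\begin{proof}
Let $I\subseteq\P^{1}\times\P^{1}\times\P^{1}$, with coordinates $(t_{0}:t_{1})$, $(a:b)$, $(a':b')$, be the divisor
\[a'(t_{0}t_{1}a+t_{0}^{2}b)=b'(t_{0}^{2}a+t_{1}^{2}b).\]
As a quadratic form in $t_{0},t_{1}$, this equation has coefficients $a'b-ab'$, $aa'$ and $-bb'$. If the first one vanishes then $(a:b)=(a':b')$, and the other two cannot both vanish. Hence $I$ is finite over the last two factors. By Lemma \ref{corr} and Proposition \ref{prime}, the set $\Sigma$ of points of $\P^{1}(\Q)$ which correspond under $I$ to some pair of prime points is liftable.

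Let $N'=N\prod_{\rho\in R}\rho(\rho^{3}+1)$, and let $\Omega\subseteq\P^{1}(\Q)$ be the set of points $(t_{0}:t_{1})$ with $t_{0},t_{1}$ coprime integers such that
\[t_{0},t_{1}\ge0,\qquad t_{0}^{2}\equiv1\pmod{N'},\qquad t_{1}\equiv0\pmod{N'}.\]
Since $\operatorname{SL}_{2}(\Z)$ is transitive on primitive vectors and has finite image modulo $N'$, finitely many of its elements suffice to bring every primitive vector to $(1,0)$ modulo $N'$. Changing signs, we see that $\P^{1}(\Q)$ is covered by finitely many images of $\Omega$ under automorphisms of $\P^{1}$. It is thus enough to prove that $\Omega\setminus\Sigma$ is finite.

Fix $(t_{0}:t_{1})\in\Omega$. Given indeterminates $A,B$, set
\[a=1+NA,\qquad b=NB,\qquad a'=t_{0}^{2}a+t_{1}^{2}b,\qquad b'=t_{0}t_{1}a+t_{0}^{2}b.\]
These satisfy the equation of $I$, and $(a,b)\equiv(a',b')\equiv(1,0)\pmod N$. We want to apply Proposition \ref{gtz} to the $8g+20$ polynomials
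\[\psi_{\rho}=\rho a+b,\qquad\psi'_{\rho}=\rho a'+b'=(\rho t_{0}^{2}+t_{0}t_{1})a+(\rho t_{1}^{2}+t_{0}^{2})b,\qquad\rho\in R.\]

Discarding finitely many points of $\Omega$, we may assume that $t_{0},t_{1}>0$, that $t_{0}^{4}\neq t_{0}t_{1}^{3}$, and that $\rho t_{0}^{2}+t_{0}t_{1}\neq\sigma(\rho t_{1}^{2}+t_{0}^{2})$ for all $\rho,\sigma\in R$. The linear parts then have positive coefficients and are pairwise non-proportional.

Let $p$ be a prime. If $p$ divides $N$, then $\psi_{\rho}\equiv\psi_{\rho}'\equiv\rho\not\equiv0\pmod p$. Assume that $p$ does not divide $N$, so that $p>8g+20$. We claim that all our polynomials are non-constant modulo $p$. This is clear for $\psi_{\rho}$. If $\psi'_{\rho}$ is constant, then
\[t_{0}(\rho t_{0}+t_{1})\equiv\rho t_{1}^{2}+t_{0}^{2}\equiv0\pmod p.\]
Since $t_{0},t_{1}$ are coprime, either $p$ divides $t_{0}$ and $\rho$, or $t_{1}\equiv-\rho t_{0}$ and $p$ divides $\rho^{3}+1$. In both cases $p$ divides $N'$, but then $\rho t_{1}^{2}+t_{0}^{2}\equiv1\pmod p$, a contradiction. This proves the claim. Each polynomial therefore vanishes at exactly $p$ points of $\F_{p}^{2}$, and their product does not vanish everywhere because $(8g+20)p<p^{2}$.

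Proposition \ref{gtz} now gives $A,B>0$ such that $(a:b)$ and $(a':b')$ are both prime points, hence $(t_{0}:t_{1})\in\Sigma$.
\end{proof}

\subsection{Higher dimension and higher degree}

\begin{corollary}\label{space}
For all $n,d\ge1$, the set of points $y\in\P^{n}(\bar{\Q})$ with $[\Q(y):\Q]\le d$ is liftable.
\end{corollary}

\begin{proof}
Let us first show that, for fixed $d$, the case $n=1$ implies the general one. Let $I\subseteq\P^{n}\times\prod_{i<j}\P^{1}$ be defined by the equations $b_{ij}y_{i}=a_{ij}y_{j}$, where $(a_{ij}:b_{ij})$ are coordinates on the factor of index $(i,j)$. A geometric fiber of $I\to\prod_{i<j}\P^{1}$ is a linear subspace of $\P^{n}$ on which any two coordinates are linearly dependent, hence it has at most one point. Every $y\in\P^{n}(\bar{\Q})$ lifts to a point of $I$ defined over $\Q(y)$, and we may apply Lemma \ref{corr}.

Together with Proposition \ref{line}, this shows that $\P^{n}(\Q)$ is liftable for every $n$. Now identify $\P^{d}$ with the space of binary forms of degree $d$, and let $I\subseteq\P^{1}\times\P^{d}$ be the universal zero scheme, which is finite over $\P^{d}$. Every point of $\P^{1}(\bar{\Q})$ of degree at most $d$ is a zero of a form in $\P^{d}(\Q)$, hence the case $n=1$ follows from Lemma \ref{corr}.
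\end{proof}

\subsection{Smoothing the total space}

The schemes constructed so far may be singular and disconnected. We can embed them in a smooth variety without adding any curve of small genus.

\begin{proposition}\label{smooth}
Let $Y$ be a smooth projective variety over a number field $k$, and $f_{0}:X_{0}\to Y$ a contracting morphism from a projective scheme. There exist a smooth projective variety $X$ over $k$ with ample canonical bundle, a closed embedding $X_{0}\subseteq X$ and a contracting morphism $f:X\to Y$ extending $f_{0}$.
\end{proposition}

\begin{proof}
Embed $X_{0}$ over $Y$ in $P=\P^{r}\times Y$ for some $r\ge1$, with ideal sheaf $\mathcal{I}$, and let $n=\dim P$. Let $H$ be the product of $2n+1$ copies of a smooth projective curve of genus $g+2$ with a rational point, and fix $o\in H(k)$. Choose very ample line bundles $L$ on $P$ and $M$ on $H$. Choose an integer $a\ge2n+1$ such that $\mathcal{I}\otimes L^{a}$ is globally generated and $\omega_{P}\otimes L^{a}$ is ample.

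Let $W$ be the space of sections of $L^{a}\boxtimes M$ on $P\times H$ which vanish on $X_{0}\times\{o\}$. It contains
\[\HH^{0}(\mathcal{I}\otimes L^{a})\otimes\HH^{0}(M)\qquad\text{and}\qquad\HH^{0}(L^{a})\otimes\HH^{0}(\mathfrak{m}_{o}\otimes M),\]
hence its base locus is $X_{0}\times\{o\}$. Let $X\subseteq P\times H$ be the zero scheme of a general $(s_{0},\dots,s_{n})\in W^{n+1}$, and let $f$ be the projection to $Y$. Since $k$ is infinite, we may check over $\bar{k}$ that a general choice has the required properties.

By Bertini's theorem, $X$ is smooth of codimension $n+1$ outside $X_{0}\times\{o\}$. At a point $(x,o)$ with $x\in X_{0}$, differentiation along $H$ gives a surjective linear map from $W$ to a space of dimension $2n+1$. The $(n+1)\times(2n+1)$ matrices of rank at most $n$ have codimension $n+1>\dim X_{0}$. Thus for a general choice the differentials of $s_{0},\dots,s_{n}$ are independent at every such point, and $X$ is smooth of dimension $2n$. It is geometrically connected, being a positive dimensional complete intersection of ample divisors. By adjunction, $\omega_{X}$ is the restriction of $(\omega_{P}\otimes L^{a(n+1)})\boxtimes(\omega_{H}\otimes M^{n+1})$, which is ample.

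Let us study the fibers of $X\to H$. The fiber over $o$ is cut out in $P$ by $n+1$ general sections of $\mathcal{I}\otimes L^{a}$, hence it coincides with $X_{0}$ as a set. If $q\neq o$, restriction to $P\times\{q\}$ maps $W$ onto $\HH^{0}(L^{a})$. Vanishing on a given positive dimensional subvariety of $P$ imposes at least $a+1$ conditions on $\HH^{0}(L^{a})$. Intersecting with one section at a time, we deduce that the $n$-tuples of sections with infinitely many common zeros have codimension at least $a+1$ in $\HH^{0}(L^{a})^{n}$. Since $a+1>\dim H$, for a general choice all the fibers over $H\setminus\{o\}$ are finite.

Finally, let $T\to X_{\CC}$ be a non-constant morphism from a curve of genus at most $g$. The composition $T\to H_{\CC}$ is constant. By the above, $T$ maps to $X_{0,\CC}$, and thus it is contracted by $f$.
\end{proof}

Let us prove Theorem B. Embed $Y$ in $\P^{n}_{k}$. By Corollary \ref{space}, there is a contracting morphism $X'\to\P^{n}$ over $\Q$ which is surjective on $h$-points for every number field $h$ of degree at most $d\,[k:\Q]$. Let $X_{0}\subseteq X'_{k}$ be the inverse image of $Y$. Then $X_{0}\to Y$ is contracting, and it is surjective on $h$-points for every extension $h/k$ of degree at most $d$. Proposition \ref{smooth} gives the desired variety $X$.

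For Theorem A, take $k=\Q$, $Y=\P^{1}$ and $d=g=1$. The generic fiber of $f$ is smooth, and its canonical bundle is the restriction of $\omega_{X}$. If $X\to C\to\P^{1}$ is the Stein factorization, then $C(\Q)\to\P^{1}(\Q)$ is surjective, so $C=\P^{1}$ by Hilbert's irreducibility theorem. The generic fiber is thus geometrically connected, and Theorem A is proved.

\section{Polynomial surjections $\Q^{n}\to\Q$}

It remains to prove Theorem C. As in Putnam's trick \cite{put60}, we look for a polynomial which restricts to a coordinate function on a given subscheme of $\A^{n}$, and whose other values are harmless. Here harmless means of large degree, or constant, on $\CC(t)$-points.

\subsection{Polynomials which do not decrease the degree}

We use repeatedly that the degree of a sum, a product or a quotient of two rational functions is at most the sum of their degrees. The next lemma is an estimate of Mason-Stothers type, compare \cite{cor99}.

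\begin{lemma}\label{degree}
For every $m\ge1$ there is a polynomial $G\in\Z[y_{1},\dots,y_{m}]$ with $G(0)=0$ such that $\deg G(y_{1},\dots,y_{m})\ge\max_{i}\deg y_{i}$ for all $y_{1},\dots,y_{m}\in\CC(t)$.
\end{lemma}

\begin{proof}
By iteration it is enough to treat the case $m=2$, and we take $G(x,y)=x^{7}+y^{7}+x$. Let $x,y\in\CC(t)$ and $D=\max(\deg x,\deg y)$. If $x=0$ the inequality is clear. If $y$ is a constant multiple of $x$, then $G(x,y)$ is a non-constant polynomial in $x$, and its degree is at least $\deg x=D$.

Otherwise $w=x/y$ has degree $\delta>0$. Write $\psi=x^{7}+y^{7}=y^{7}(w^{7}+1)$. By Riemann-Hurwitz there are at least $7\delta-(2\delta-2)>5\delta$ distinct points where $w^{7}=-1$, and each of them is a zero of $\psi$ or a pole of $y$. Thus
\[5\delta\le\deg\psi+\deg y,\qquad7\deg y\le\deg\psi+7\delta.\]
Eliminating $\delta$ we get $7\deg y\le3\deg\psi$, and by symmetry the same holds for $x$. Hence $7D\le3\deg\psi\le3\deg G(x,y)+3D$, which gives $\deg G(x,y)\ge D$.
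\end{proof}

\subsection{Construction of the polynomial}

By Corollary \ref{space} with $g=0$, there is a morphism $f:X\to\P^{1}$ from a projective scheme over $\Q$ which contracts all rational curves and is surjective on $h$-points whenever $[h:\Q]\le d$. Let $U$ be the disjoint union of finitely many affine open subsets covering $f^{-1}(\A^{1})$. Embed $U$ as a closed subscheme of $\A^{n}$ so that the first coordinate $x_{1}$ is $f$, and let $q_{1},\dots,q_{r}\in\Z[x_{1},\dots,x_{n}]$ be equations for $U$. With $G$ given by Lemma \ref{degree} for $m=2r$, define
\[\Gamma=G(q_{1},x_{1}q_{1},\dots,q_{r},x_{1}q_{r}),\qquad F=x_{1}+\Gamma^{e+3}.\]
We have $F=f$ on $U$, hence $F:h^{n}\to h$ is surjective whenever $[h:\Q]\le d$.

Let $x=(x_{1},\dots,x_{n})\in\CC(t)^{n}$. If $q_{i}(x)=0$ for every $i$, then $x$ is a $\CC(t)$-point of $U$ and induces a morphism $\P^{1}_{\CC}\to X_{\CC}$. It follows that $F(x)=x_{1}$ is constant.

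If $q_{i}(x)\neq0$ for some $i$, let $D=\deg\Gamma(x)$. By Lemma \ref{degree}, both $q_{i}(x)$ and $x_{1}q_{i}(x)$ have degree at most $D$, and thus $\deg x_{1}\le2D$. If $D=0$ then $F(x)$ is constant, and otherwise
\[\deg F(x)\ge(e+3)D-2D>e.\]
This proves Theorem C.

\end{document}
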